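\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Dt{\partial_t}
\def\Dx{\Delta_x}
\def\eb{\varepsilon}
\def\Cal{\mathcal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Sharp conditions for bi-Lipschitz Man\'e projectors]{Sharp conditions for bi-Lipschitz Man\'e projectors for Ginzburg-Landau type equations on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the attractor of every dissipative equation $\Dt\Psi=(1+i\omega)\Dx\Psi+f(x,\Psi,\bar\Psi)$ on the torus $\T^d$ has a bi-Lipschitz Man\'e projector if and only if $d\le2$, or $d=3$ and $\omega\ne0$. In each of the remaining cases we construct a smooth nonlinearity for which there is neither such a projector nor an inertial manifold. For $\omega=0$ it does not depend on $x$. This gives a two-component reaction-diffusion system on $\T^3$ without a Lipschitz finite-dimensional reduction and confirms a conjecture of Kostianko.
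\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}

A dissipative parabolic equation in a bounded domain usually has a compact global attractor $\Cal A$ of finite box-counting dimension, see \cite{BV,Rob}. This suggests that its long-time behaviour can be described by a system of ODEs. Whether this is so depends on how regular the description is required to be.

The Man\'e theorem provides a finite-rank projector $P$ which is one-to-one on $\Cal A$ and has a H\"older continuous inverse there. Since a H\"older vector field need not determine its solutions, one asks for a {\it Lipschitz Man\'e projector}, that is, a bounded finite-rank projector in the phase space $\Phi$ such that
$$
\|\Psi_1-\Psi_2\|_\Phi\le C\|P(\Psi_1-\Psi_2)\|_\Phi,\qquad \Psi_1,\Psi_2\in\Cal A.
$$
By a theorem of Romanov \cite{R1}, it exists exactly when the dynamics on $\Cal A$ is Lipschitz backward in time. It exists, in particular, if the equation has an inertial manifold (IM), which is classically derived from a spectral gap condition \cite{FST,Z}.

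Several methods work without spectral gaps. Mallet-Paret and Sell \cite{MPS} treated scalar reaction-diffusion equations on $\T^3$ by spatial averaging; see \cite{KLSZ} for its later development and \cite{Ku} for recent progress in one dimension. Kostianko \cite{K} combined spatial and temporal averaging for the equation
\begin{equation}\label{1.eq}
\Dt\Psi=(1+i\omega)\Dx\Psi+f(x,\Psi,\bar\Psi),\qquad x\in\T^d=(\R/2\pi\mathbb Z)^d,
\end{equation}
with $f$ independent of $x$, and obtained a Lipschitz Man\'e projector for $d=3$, $\omega\ne0$. Under the same conditions, Kostianko, Sun and Zelik \cite{KSZ} constructed an IM. In the last remark of \cite{K} it is conjectured that the result fails for $\omega=0$.

The known counterexamples do not decide this. Attractors without Lipschitz Man\'e projectors were found for abstract equations with nonlocal nonlinearities \cite{EKZ} and for one-dimensional systems with advection terms \cite{KZ}. For reaction-diffusion equations only {\it normally hyperbolic} IMs have been excluded, by Mallet-Paret, Sell and Shao \cite{MPSS} for $d=4$ and by Romanov \cite{R2,R3} for two-component systems with $d=3$. These obstructions come from the spectra of equilibria, and they are compatible with the existence of an IM \cite[Proposition 3.5]{R3}.

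The aim of this paper is to prove the conjecture and to find the exact range of $(d,\omega)$ in which the reduction is always possible. Let us outline the method for $\omega=0$. We start with a system having a family of equilibria at which the linearization splits into two scalar operators. The spectrum of the first one is fixed, and that of the second one moves along the family. One of the unknowns serves as a slow clock, so that $C^\infty$-small autonomous perturbations act as time-dependent controls. They can move a solution along the family, and they can couple the two operators near one point of the torus. A weak coupling followed by a long wait only excites less damped modes. However, the order of the modes depends on the equilibrium, and by going back and forth we reach arbitrarily high frequencies. The main difficulty is that a function of two real variables gives little control over the dependence on $x$, so the coupling also excites modes which we cannot steer. We therefore follow subspaces rather than single vectors, and count such modes as a gain.

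Raising the frequency by alternating two linear operators, with a clock variable making the system autonomous, is an idea of \cite{EKZ,KZ}. A slow drift along a continuum of equilibria, caused by a flat perturbation, was used in \cite{PR}. The principle that small perturbations mix directions which are not separated by a dominated splitting is familiar in smooth dynamics, see e.g.\ \cite{BDP}.

We take $\Phi=H^s(\T^d)$, where $s\ge2$ is the least integer greater than $d/2$ with this property, and call a smooth $f$ {\it dissipative} if \eqref{1.eq} is globally solvable in $\Phi$ and
$$
\|\Psi(t)\|_\Phi\le Q(\|\Psi(0)\|_\Phi)e^{-\alpha t}+C_*,\qquad t\ge0,
$$
for some $\alpha,C_*>0$ and an increasing function $Q$. This is the case if $f=-\Psi$ for large $|\Psi|$. The attractor $\Cal A$ is then bounded in all Sobolev spaces and consists of the values of the solutions which are bounded on $\R$. Our main result is the following.

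\begin{theorem}\label{Th.main}
Let $d\ge1$ and $\omega\in\R$. The following are equivalent:
\begin{enumerate}
\item[(i)] for every dissipative $f$, the attractor of \eqref{1.eq} has a Lipschitz Man\'e projector;
\item[(ii)] $d\le2$, or $d=3$ and $\omega\ne0$.
\end{enumerate}
If {\rm(ii)} fails, there is a smooth $f$, equal to $-\Psi$ for large $|\Psi|$, such that
\begin{equation}\label{1.inf}
\inf\left\{\frac{\|\Psi_1-\Psi_2\|_{H^{-1}}}{\|\Psi_1-\Psi_2\|_{L^2}}:\ \Psi_1,\Psi_2\in\Cal A,\ \Psi_1\ne\Psi_2\right\}=0.
\end{equation}
This attractor lies neither in a finite-dimensional $C^1$-submanifold of $\Phi$ nor in a Lipschitz graph over a finite-dimensional subspace, so there is no IM. For $\omega=0$ and $d\ge3$, such an $f$ can be chosen independent of $x$.
\end{theorem}

The implication (ii)$\Rightarrow$(i) follows from the works cited above; the converse is new. In particular, the assumption $\omega\ne0$ in \cite{K,KSZ} is necessary in the class of equations considered there. For $d\ge4$ and $\omega\ne0$ our nonlinearity does depend on $x$, see Remark \ref{Rem.open}. Sections \ref{s2} and \ref{s3} contain the linear analysis for $\omega=0$, and the theorem is proved in section \ref{s4}.

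\section{The model system and its linearization}\label{s2}

In this section and the next one, $d=3$ and $\omega=0$. In the half-plane $\Ree\Psi>0$ we write $\Psi=r(1+iy)$ and $f=(1+iy)F(r,y)+irG(r,y)$ with real $F,G$. Then \eqref{1.eq} becomes
\begin{equation}\label{2.sys}
\Dt r=\Dx r+F(r,y),\qquad \Dt y=\Dx y+2r^{-1}\nabla r\cdot\nabla y+G(r,y).
\end{equation}
We only consider solutions which are even in each $x_j$. Let $H$ be the space of such real functions in $L^2(\T^3)$, with the normalized measure, and let $\<\cdot\>$ denote the mean value. An orthonormal basis is $e_k=\prod_je_{k_j}(x_j)$, $k\in\mathbb N_0^3$, where $e_0=1$ and $e_l=\sqrt2\cos lx$. The {\it shell} $H_n$ is the span of the $e_k$ with $|k|^2=n$, and $P_n$ is the orthoprojector onto it. The symbols $H_{\le n}$, $P_{\le n}$, $P_{<n}$ have the obvious meaning. By the three squares theorem, $H_n\ne0$ if $n\equiv1,2\pmod 4$. Thus any three consecutive shells include a nonzero one.

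For $F=r-1$, $G=0$, the system has the equilibria $(r_a,\mathrm{const})$, where
$$
r_a=1+\sum_{j=1}^3a_j\cos x_j,\qquad a\in\Cal O:=\{a\in\R^3:\ |a_1|+|a_2|+|a_3|<1\}.
$$
In the variables $(\delta r,r\delta y)$, the linearization at such an equilibrium is the direct sum of
$$
A=\Dx+1\quad\text{and}\quad L_a=\Dx+c_a,\qquad c_a=1-1/r_a.
$$
Let $0=\lambda_1(a)\ge\lambda_2(a)\ge\dots$ be the eigenvalues of $L_a$ in $H$, let $\chi_1,\chi_2,\dots$ be orthonormal eigenfunctions, and let $E_m(a)$ be the span of the first $m$ of them. We call $a$ {\it regular} if no eigenfunction of $L_a$ in $H$ vanishes at $x=0$. In that case all eigenvalues are simple.

\begin{lemma}\label{Lem.gen}
Regular points form a residual subset of $\Cal O$.
\end{lemma}
\begin{proof}
Let $\Cal O_R$ be the set of $a$ for which no eigenfunction with eigenvalue $\ge-R$ vanishes at $0$. It is open, and we must show that it is dense.

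We first find points of $\Cal O_R$ arbitrarily close to $0$. Let $a=s(1,t,0)$ and $W=\cos x_1+t\cos x_2$, so that $c_a=sW-s^2W^2+O(s^3)$. Since $P_nWP_n=0$, the splitting of the shell $H_n$ is governed by the second-order operator
$$
\Cal H=P_n\big(W(-n-\Dx)^{-1}W-W^2\big)P_n.
$$
Namely, if $\Cal H$ has simple spectrum, the perturbed eigenfunctions converge uniformly to its eigenvectors as $s\to0$, see \cite{Ka}.

Put $p_l=(e_l\cos x,e_{l+1})^2$, so that $p_0=1/2$ and $p_l=1/4$ for $l\ge1$, and put $p_{-1}=0$. The diagonal entries of $\Cal H$ are $\beta(k_1)+t^2\beta(k_2)$, where
$$
\beta(l)=p_l\Big(\frac1{2l+1}-1\Big)-p_{l-1}\Big(\frac1{2l-1}+1\Big).
$$
Thus $\beta(0)=0$, $\beta(1)=-7/6$, and $\beta(l)=-2l^2/(4l^2-1)\in[-8/15,-1/2)$ for $l\ge2$. These numbers are distinct. The only off-diagonal entries connect $(l,l+1,k_3)$ with $(l+1,l,k_3)$. For them the two resolvent terms cancel, and the entry is $-2tp_l$.

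Hence, as $t\to0$, the eigenvectors of $\Cal H$ tend to the $e_k$, and the eigenvalues are $\beta(k_1)+t^2\tilde\beta(k_1,k_2)+O(t^4)$. Here $\tilde\beta(k_1,k_2)=\beta(k_2)$ unless $|k_1-k_2|=1$, in which case the term $4p_{\min(k_1,k_2)}^2/(\beta(k_1)-\beta(k_2))$ is added. The exceptional values are
$$
\tilde\beta(0,1)=-\tfrac{13}{42},\quad \tilde\beta(1,0)=-\tfrac67,\quad \tilde\beta(1,2)=-\tfrac{529}{570},\quad \tilde\beta(2,1)=-\tfrac{44}{57},
$$
and $\tilde\beta(l,l+1)<-7$, $\tilde\beta(l+1,l)>6$ for $l\ge2$. So $\tilde\beta(k_1,\cdot)$ is injective. Since $(k_1,k_2)$ determines $k$ within a shell, $\Cal H$ has simple spectrum for small $t\ne0$. As $e_k(0)\ne0$, we get $a\in\Cal O_R$ by taking first $t$ and then $s$ small.

Now let $a'\in\Cal O$ be arbitrary and join it by a segment to a point $a''$ near $0$. By Rellich's theorem \cite{Ka}, the eigenvalues and eigenfunctions along the segment form analytic branches. Each eigenvalue branch varies by at most a constant $C=C(a')$. Choose $a''\in\Cal O_{R+C}$. The finitely many branches which meet $[-R,\infty)$ are distinct at $a''$, and their eigenfunctions do not vanish at $0$ there. By analyticity, all but finitely many points of the segment belong to $\Cal O_R$.
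\end{proof}

We will use the classical asymptotics of the Neumann eigenvalues $\mu_0<\mu_1<\dots$ of $-\partial_x^2+Q(x)$ on $(0,\pi)$ with smooth $Q$, see \cite{LS}:
\begin{equation}\label{2.as}
\mu_l=l^2+\<Q\>+o(1),\qquad l\to\infty.
\end{equation}

\begin{lemma}\label{Lem.shift}
There are $C_0>0$, $\nu\ge2C_0$, an integer $n_0\equiv1\pmod4$ and regular points $a^1$ and $a^0=e^{-\nu}a^1$ with positive coordinates such that $\|\partial_sc_{sa^1}\|_{L^\infty}\le C_0/2$ for $0\le s\le1$, and for every $n\ge n_0$ there is $m$ with
\begin{equation}\label{2.shift}
\lambda_m(a^0)>1-n,\qquad \lambda_m(a^1)<-n-3.
\end{equation}
\end{lemma}
\begin{proof}
For $\bar a=(\alpha,0,0)$ the eigenvalues of $L_{\bar a}$ are $-\mu_l-k_2^2-k_3^2$, where the $\mu_l\ge0$ correspond to $Q=-c_{\bar a}$. Since $\<Q\>=(1-\alpha^2)^{-1/2}-1$, we can fix $\alpha<1$ and $l_0$ such that $\mu_l\ge l^2+10$ for $l\ge l_0$. Take a small ball near $\bar a$, consisting of points with positive coordinates, on which $\|c_a-c_{\bar a}\|_{L^\infty}\le1$ and the derivative bound holds with a common $C_0$. Fix $\nu\ge2C_0$ such that $\|c_{e^{-\nu}a}\|_{L^\infty}<1$ on this ball. By Lemma \ref{Lem.gen}, the ball contains a point $a^1$ such that $a^1$ and $a^0$ are regular.

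Let $m=\dim H_{\le n-2}$. The first inequality in \eqref{2.shift} follows from the min-max principle. By the same principle, the number of eigenvalues of $L_{a^1}$ in $[-n-3,\infty)$ is at most
$$
\#\{k:\ \mu_{k_1}+k_2^2+k_3^2\le n+4\}\le\dim H_{\le n-6}+O(n^{1/4}).
$$
Indeed, the counted points with $|k|^2>n-6$ have $k_1<l_0$ and $|k_2^2+k_3^2-n|\le l_0^2+6$, and an integer $j$ has $O(j^{1/4})$ representations as a sum of two squares. On the other hand, one of the integers $j\in[n-5,n-2]$ is $1$ modulo $4$. By the theorems of Gauss and Siegel \cite{G,S}, $\dim H_j\ge cj^{1/3}$ for such $j$. So the above number is less than $m$ for large $n$.
\end{proof}

We conclude with a standard tool.

\begin{lemma}\label{Lem.bvp}
Let $\lambda_{m+1}(a)<\gamma<\lambda_m(a)$. There are $c,C>0$ such that, for every $0<T\le\infty$ and $\|B\|_{L^\infty((0,T)\times\T^3)}\le c$, the equation
$$
\Dt w=L_aw+B(t,x)w+h(t)
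$$
has a solution with $w(0)\in E_m$, $w(T)\perp E_m$ (if $T<\infty$) and
$$
\sup_te^{-\gamma t}\|w(t)\|\le C\sup_te^{-\gamma t}\|h(t)\|.
$$
It depends continuously on $B$ and $h$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthoprojector onto $E_m$. Apply the contraction principle in the weighted norm to the equation
$$
w(t)=\int_0^te^{(t-s)L_a}(1-\Pi)(Bw+h)\,ds-\int_t^Te^{(t-s)L_a}\Pi(Bw+h)\,ds.\qedhere
$$
\end{proof}

\section{Key construction for the equation of variations}\label{s3}

Fix a compact interval $J\subset(0,\infty)$ whose interior contains the range of $r_{a^1}$, and put $\rho_0=(a^0_1+a^0_2+a^0_3)/2$. The next definition involves parameters $M\in\mathbb N$, $\eb>0$ and $0<\sigma<1/20$.

\begin{definition}
A {\it control of length} $k\in\mathbb N_0$ is a pair of smooth functions $F,G$ on $J\times\R$ such that
\begin{enumerate}
\item[(C1)] $(F,G)=(r-1,\sigma)$ for $y\le\sigma$ and for $y\ge k-\sigma$;
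\item[(C2)] for $|r-1|\le\rho_0$ we have $F=p(y)(r-1)$ and $G=g(y)>0$;
\item[(C3)] $\|F-r+1\|_{C^M}+\|G\|_{C^M}\le\eb$.
\end{enumerate}
A {\it run} consists of such a control, a solution of \eqref{2.sys} on some interval $[0,T]$, $T\ge0$, and a solution $(\delta r,\delta y)$ of the equation of variations along it. The solution must start at $(r_{a^0},0)$ and take values in $\operatorname{int}J\times(-\sigma,k+\sigma)$, and the variation must start in $H_{\le n_0}\times\{0\}$. The {\it outcome} of the run is
$$
(r,\ y-k,\ \delta r,\ r\delta y)\big|_{t=T}\in C(\T^3)\times C(\T^3)\times H\times H.
$$
A vector $(v,z)\in H\times H$ is {\it attainable at $a$ in $k$ steps} if $(r_a,0,v,z)$ is a limit of outcomes of runs of length $k$. A subspace is attainable if all its vectors are.
\end{definition}

\begin{theorem}\label{Th.key}
For every $N$ there is $k_N$ with the following property. For all $M$, $\eb$ and all sufficiently small $\sigma$, there are $n\ge N$ and $0\ne\psi\in H_n$ such that $(\psi,0)$ is attainable at $a^0$ in at most $k_N$ steps.
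\end{theorem}

\begin{proof}
We split the proof into five steps.

{\it Step 1. Elementary blocks.} A {\it block} is a control of length one together with a solution which starts at some $(r_a,0)$ and stays in $\operatorname{int}J\times(-\sigma,1+\sigma)$. It can be appended to a run of length $k$: use the old control for $y\le k+\sigma$ and the block, shifted by $k$, for $y\ge k-\sigma$. The run does not see the new control. If its outcome is close to the initial state of the block, its continuation is close to the block and does not see the old control. Consequently, if blocks are applied to vectors attainable in $k$ steps, then every limit of their outcomes of the form $(r_{a'},0,v,z)$ gives a vector attainable at $a'$ in $k+1$ steps.

Fix $\varphi\in C_0^\infty(1/4,3/4)$ with $0\le\varphi\le1=\max\varphi$. All our blocks use the clock
$$
\dot Y=g(Y),\quad Y(0)=0,\qquad g(y)=\sigma\big(1-(1-\kappa)\varphi(y)\big),\quad 0<\kappa\le1.
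$$
The duration $T$ of the block is defined by $Y(T)=1$. By the choice of $\kappa$, it can be given any value $T\ge1/\sigma$. We take $\sigma$ so small that $\|g\|_{C^M}\le\eb/2$ for all $\kappa$. Note that $\dot Y=\sigma$ for $t\le5$ and for $t\ge T-5$.

Put $\zeta=y-Y(t)$, and describe variations by
$$
v=\delta r,\qquad z=\sigma\dot Y^{-1}(r\delta y+\zeta\delta r).
$$
The equation for $z$ is obtained by linearizing $\Dt(r\zeta)=\Dx(r\zeta)+\zeta F+r(G-\dot Y)$ and using $\ddot Y=g'(Y)\dot Y$. We need two cases.

In a block of {\it type I}, $G=g(y)$, so $y\equiv Y(t)$ and we may prescribe $F$ as a function of $r$ and $t=Y^{-1}(y)$. We will have $F_t=0$ unless $1<t<4$ or $T-4<t<T-1$. Then the $C^M$-norm in $(r,y)$ is controlled by the one in $(r,t)$ uniformly in $T$, and
\begin{equation}\label{3.I}
\Dt v=\Dx v+F_rv+\sigma^{-1}F_t\,z/r,\qquad \Dt z=\Dx z+(F/r)z.
\end{equation}
In a block of {\it type II}, $F=r-1$, so $r\equiv r_a$ and
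\begin{equation}\label{3.II}
\begin{gathered}
\Dt v=Av,\qquad \Dt z=L_az+Bz+Dv,\\
B=G_y-g'(Y),\qquad D=\sigma\dot Y^{-1}\big(\zeta(r^{-1}-G_y)+G-\dot Y+rG_r\big).
\end{gathered}
\end{equation}

The {\it waiting block} has $F=r-1$, $G=g$, and acts by $(e^{TA},e^{TL_a})$. The {\it drift block} is of type I with
\begin{equation}\label{3.drift}
F=(1+\tau\vartheta(t))(r-1),\qquad \tau=\nu/(T-3).
\end{equation}
Here $\vartheta=0$ outside $(1,T-1)$, $\vartheta=1$ on $[2,T-2]$, the two transitions are monotone and of fixed shape, and $\int\vartheta\,dt=T-3$. For large $T$ this is a control. It takes $r_{a^0}$ to $r_{a^1}$ and $(v,0)$ to $(e^\nu e^{TA}v,0)$. Replacing $\nu$ by $-\nu$ gives the way back. So if $U$ is a finite-dimensional $A$-invariant subspace and $U\times\{0\}$ is attainable at one of the points $a^0,a^1$, then it is attainable at the other one in one more step.

Finally, for $a\in\{a^0,a^1\}$ the function $r_a$ attains its maximum only at $x=0$. For $0<\rho<\rho_0$, let $q$ be a smooth convex function which vanishes exactly for $r\le r_a(0)-\rho$. Then
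\begin{equation}\label{3.q}
0\le q(r_a)\le\rho\, q'(r_a),
\end{equation}
and both $q(r_a)$ and $q'(r_a)$, normalized in $L^1$, tend to the Dirac mass at $0$ as $\rho\to0$. Adding multiples of $q(r)$ to $F$ or $G$ preserves (C2).

{\it Step 2. Adding modes of the second component.}

\begin{lemma}\label{Lem.fill}
Let $a\in\{a^0,a^1\}$, let $U,V\subset H$ be finite-dimensional and invariant under $A$ and $L_a$ respectively, and let $U\times V$ be attainable at $a$. Let $\lambda\ge-N-C_0$ be the least eigenvalue of $(A,L_a)$ on $U\times V$. Assume that it occurs in only one of the two factors, and that this factor contains a corresponding eigenfunction which does not vanish at $0$. Let $m$ be the least index with $\chi_m\notin V$, and assume that $\lambda_m>\lambda$. Then $U\times(V\oplus\R\chi_m)$ is attainable at $a$ in one more step, provided that $\sigma\le\sigma_0(N)$.
\end{lemma}
\begin{proof}[Proof of the lemma]
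The attainable set is closed. So it suffices to attain $(v_*,z_*+s\chi_m)$, where $s\in\R$ and the $\lambda$-component $\psi$ of $(v_*,z_*)\in U\times V$ satisfies $\psi(0)\ne0$. Put $\ell=\lambda_m-\lambda$ and $\theta=\sigma\|\varphi'\|_{L^\infty}$. Only finitely many values of $\ell$ occur for a given $N$, so we may assume that $\theta<\ell/8$. Fix a nonzero $b\in C_0^\infty(1,2)$, $b\ge0$, and take the type II block with
$$
G=g(y)+\eta\, b(y/\sigma)q(r),\qquad |\eta|\le Ke^{-\ell T}.
$$
The function $q$ and the number $K$ will be chosen independently of $T$. Below, $o(1)$ refers to $T\to\infty$ and is uniform in $\eta$.

We have $\zeta(0)=0$ and
$$
\Dt\zeta-r^{-2}\operatorname{div}(r^2\nabla\zeta)=g(Y+\zeta)-g(Y)+\eta\, b(y/\sigma)q(r).
$$
The left-hand side generates a contraction semigroup in $L^p(r^2dx)$, and $|g'|\le\theta$. Hence $\sup|\zeta|=O(|\eta|Te^{\theta T})=o(1)$. It follows that the last term vanishes for $t\ge3$, and therefore
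$$
\|\zeta(t)\|_{L^p}\le C|\eta|e^{\theta t}\|q(r)\|_{L^p},\qquad p=1,\infty.
$$
Since $\sigma/\dot Y\le e^{\theta t}$, formulas \eqref{3.II} give $\|B\|_{L^\infty}+\|D\|_{L^\infty}\le C'|\eta|e^{2\theta t}$, where $C'$ denotes constants independent of $T$ and $\eta$. More precisely,
\begin{equation}\label{3.BD}
\begin{aligned}
\|B-\eta\sigma^{-1}b'(t)q(r)\|_{L^1}&\le|\eta|\big(C\sigma e^{2\theta t}\|q(r)\|_{L^1}+o(1)\mathbf 1_{t\le3}\big),\\
\|D-\eta\, b(t)rq'(r)\|_{L^1}&\le|\eta|\big(Ce^{2\theta t}\|q(r)\|_{L^1}+o(1)\mathbf 1_{t\le3}\big),
\end{aligned}
\end{equation}
where $C$ is independent of $q$ and $\sigma$ as well.

We look for a solution of \eqref{3.II} of the form
$$
v=e^{(t-T)A}v_*,\qquad z=z^0+w,\qquad z^0=e^{(t-T)L_a}(z_*+s\chi_m).
$$
Then $\Dt w=L_aw+Bw+h$, where $h=Bz^0+Dv$ satisfies $\|h(t)\|\le C'|\eta|e^{2\theta t+\lambda(t-T)}$. Choose $\gamma$ with $\max(\lambda+\ell/2,\lambda_{m+1})<\gamma<\lambda_m$. As $\sup|B|=o(1)$, Lemma \ref{Lem.bvp} gives a solution with
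$$
w(0)\in E_m,\qquad w(T)\perp E_m,\qquad \|w(t)\|\le C'|\eta|e^{\gamma t-\lambda T}.
$$
In particular, $w(T)=o(1)$, so the outcomes converge to the required one. Since $E_{m-1}\subset V$, the initial vector lies in $U\times V$ as soon as $(z(0),\chi_m)=0$. We have
$$
(z(0),\chi_m)=se^{-\lambda_mT}-\int_0^Te^{-\lambda_mt}(h+Bw,\chi_m)\,dt=:e^{-\lambda T}\big(se^{-\ell T}-\eta I\big).
$$
The term $Bw$ contributes $o(1)$ to $I$. By dominated convergence, so do the components of $(v,z^0)$ with eigenvalues greater than $\lambda$. With $b_\ell=\int b(t)e^{-\ell t}dt>0$, estimates \eqref{3.BD} now give
$$
I=\begin{cases} b_\ell\,(rq'(r)\psi,\chi_m)+O(\|q(r)\|_{L^1})+o(1),&\psi\in U,\\[2pt]
\sigma^{-1}\ell b_\ell\,(q(r)\psi,\chi_m)+O(\sigma\|q(r)\|_{L^1})+o(1),&\psi\in V,\end{cases}
$$
where the $O$-constants are at most $C(N)\|\psi\|_{L^\infty}$.

Recall that $\psi(0)\chi_m(0)\ne0$. In the first case the first term dominates for small $\rho$, by \eqref{3.q}. In the second case $\psi$ is a multiple of one of finitely many $\chi_i$, and the first term dominates for $\sigma\le\sigma_0(N)$ and small $\rho$. So we can fix $q$ such that, for large $T$, $I$ has a constant sign and $|I|\ge c>0$, with $c$ independent of $K$. For $K>|s|/c$, the intermediate value theorem provides $\eta$ with $(z(0),\chi_m)=0$.
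\end{proof}

{\it Step 3. Drift from $a^0$ to $a^1$.} The drift is switched on and off by the clock, and this couples $z$ to $v$. The choice $\nu\ge2C_0$ makes the coupling harmless.

\begin{lemma}\label{Lem.drift}
Let $n\ge n_0$, let $m$ satisfy \eqref{2.shift}, and let $U\subset H_{\le n}$ be $A$-invariant. Assume that $U\times E_m(a^0)$ is attainable at $a^0$. Then one of the following is attainable at $a^1$ in two more steps:
\begin{enumerate}
\item[(a)] $(U\oplus\R\psi)\times\{0\}$, where $\psi\in H_j\setminus U$ for some $j\le n$;
\item[(b)] $U\times\R\chi_i(a^1)$, where $1-n-C_0\le\lambda_i(a^1)<-n-3$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of the lemma]
Use the drift block \eqref{3.drift} with $T\to\infty$. Then $r=r_{s(t)a^1}$, where $s(t)=\exp(-\nu+\tau\int_0^t\vartheta)$, and
$$
\Dt z=(\Dx+c(t))z,\qquad c(t)=(1+\tau\vartheta(t))c_{s(t)a^1}.
$$
Let $0\ne z(0)\in E_m(a^0)$. The quotient $Q=((\Dx+c)z,z)/\|z\|^2=\frac d{dt}\log\|z\|$ satisfies
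$$
\dot Q=\frac{2\|(\Dx+c-Q)z\|^2+(z\Dt c,z)}{\|z\|^2}\ge-C_0\dot s-C\tau|\dot\vartheta|.
$$
Therefore
\begin{equation}\label{3.Q}
Q(t)\ge1-n-C_0s(t)-C\tau.
\end{equation}
In particular, $z(T)\ne0$. By counting dimensions, we can choose $z(0)$ such that $z(T)\perp E_{m-1}(a^1)$ and $\|z(T)\|=1$. Since $\int_0^Ts\,dt\le T/\nu+4$ and $\nu\ge2C_0$, estimate \eqref{3.Q} gives
$$
\|z(t)\|\le Ce^{(n-1/2)T}\ \text{ for } t\le2,\qquad \|z(t)\|\le C\ \text{ for } t\ge T-2.
$$
It also shows that $z(T)$ is bounded in $H^1$.

Take $v(0)=0$. By \eqref{3.I},
$$
\Dt v=(A+\tau\vartheta)v+\sigma^{-1}\tau\dot\vartheta\,(1-1/r)z.
$$
The forcing on $(T-2,T-1)$ contributes $O(\tau)$ to $v(T)$. Since $A\le-n$ on $H_{\le n}^\perp$, the forcing on $(1,2)$ contributes $O(e^{-T/2})$ to $(1-P_{\le n})v(T)$. Thus $v(T)=\xi_T+o(1)$ with $\xi_T\in H_{\le n}$. Adding initial data from $U\times\{0\}$, we can change $\xi_T$ by any element of $U$, so we may assume that $\xi_T\perp U$.

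Divide by $1+\|\xi_T\|$ and pass to a subsequence. We obtain a nonzero limit $(\xi,z)$ with $\xi\in H_{\le n}$, $\xi\perp U$ and $z\perp E_{m-1}(a^1)$, such that $(U\times\{0\})\oplus\R(\xi,z)$ is attainable at $a^1$. Waiting blocks with $T\to\infty$ replace $(\xi,z)$ by its nonzero component with the largest eigenvalue. The eigenvalues present in $\xi$ are at least $1-n$, and those in $z$ are less than $-n-3$. So we get (a) if $\xi\ne0$. If $\xi=0$, then $\|z\|=1$ and $(L_{a^1}z,z)\ge1-n-C_0$ by \eqref{3.Q}, and we get (b).
\end{proof}

{\it Step 4. Adding a mode of the first component.} We say that $U=\bigoplus_{j\le n}U_j$, $U_j\subset H_j$, is {\it admissible of height} $n\ge n_0$ if $H_n\ne0$, $U_j=H_j$ for $j\le n_0$, and $U_j$ contains a function which does not vanish at $0$ whenever $j\le n$ and $H_j\ne0$. We write $U'\succ U$ if the sequence $(\dim U'_j)_{j\ge0}$ is lexicographically greater than $(\dim U_j)_{j\ge0}$.

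\begin{lemma}\label{Lem.new}
Let $U$ be admissible of height $n$, and let $U\times E_i(a^1)$ be attainable at $a^1$, where $\lambda_i=\lambda_i(a^1)<-n-3$. Then there is an admissible $U'\succ U$ of height at most $n+3$ such that $U'\times\{0\}$ is attainable at $a^1$ in one more step.
\end{lemma}
\begin{proof}[Proof of the lemma]
Let $H_{n'}$, $n<n'\le n+3$, be the next nonzero shell, and put $\mu=1-n'$. Since $\mu-\lambda_i>1$, there are $b_1,b_2\in C_0^\infty(1,4)$ with
$$
\int b_1e^{-t}dt=0,\qquad \int b_1e^{(\lambda_i-\mu)t}dt\ne0,\qquad \int b_2e^{-t}dt\ne0.
$$
Take the type I block with $F=r-1+(\eta b_1(t)+\alpha b_2(t))q(r)$. The condition $\<r(4)\>=1$ reads
$$
\int_1^4e^{-t}(\eta b_1+\alpha b_2)\<q(r(t))\>\,dt=0.
$$
For small $\eta$, the implicit function theorem gives a solution $\alpha=O(\eta^2)$. The only positive eigenvalue of $A$ corresponds to constants, so $r(t)=r_{a^1}+O(\eta)$ uniformly for $t\ge0$. Note that system \eqref{3.I} does not depend on $T$ here.

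The potential $F/r$ differs from $c_{a^1}$ by $O(\eta)$. Choose $\gamma$ with $\lambda_i<\gamma<\min(\lambda_{i-1},\mu)$. Lemma \ref{Lem.bvp} with $T=\infty$ gives a solution
$$
z_\eta(t)=e^{\lambda_it}\chi_i+O(\eta e^{\gamma t}),\qquad z_\eta(0)\in E_i(a^1).
$$
The corresponding $v$ with $v(0)=0$ satisfies $\sigma v(4)/\eta\to\xi$ as $\eta\to0$, where
$$
\xi=\int_1^4b_1'(t)e^{\lambda_it}e^{(4-t)A}\big(q(r_{a^1})\chi_i/r_{a^1}\big)\,dt.
$$
Hence $(P_{n'}\xi)(0)$ is a nonzero multiple of $(q(r_{a^1})\chi_i/r_{a^1},Z)$, where $Z=\sum_{|k|^2=n'}e_k(0)e_k$. As $\chi_i(0)Z(0)\ne0$, we can fix $q$ such that
\begin{equation}\label{3.nz}
(P_{n'}\xi)(0)\ne0.
\end{equation}

Let $X_\eta$ be the space of the values $v(4)$ for initial data in $U\times\R z_\eta(0)$. It converges to $X=U\oplus\R\xi$ as $\eta\to0$. The projector $P_{\le n'}$ is injective on $X$, and hence on $X_\eta$ for small $\eta\ne0$. For such a subspace, put
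$$
\gr_jX=P_j(X\cap\ker P_{<j}),\qquad \gr X=\bigoplus_{j\le n'}\gr_jX=\lim_{t\to\infty}e^{tA}X.
$$
For $t\ge4$ we have $\Dt v=Av$. Thus, for fixed $\eta$, all our solutions satisfy $\|v(T)\|\ge c\,e^{\mu T}\|v(4)\|$ and $\|z(T)\|\le Ce^{\gamma T}\|v(4)\|$. So $\gr X_\eta\times\{0\}$ is approximated as $T\to\infty$, with an error $O(\eta)$ in $r$. Let $\eta\to0$ along a sequence for which $\gr X_\eta$ converges to some $\tilde U=\bigoplus_{j\le n'}\tilde U_j$. Then $\tilde U\times\{0\}$ is attainable at $a^1$, and $\dim\tilde U=\dim U+1$.

Let $l\le n'$ be the first index with $\dim\tilde U_l\ne\dim U_l$. The rank is lower semicontinuous, so for all $j$ and small $\eta$ in the sequence,
$$
\dim P_{\le j}\tilde U=\dim P_{\le j}X_\eta\ge\dim P_{\le j}X\ge\dim P_{\le j}U.
$$
It follows that $\dim\tilde U_l>\dim U_l$, that $l>n_0$, and that equalities hold above for $j<l$. Therefore $X_\eta\cap\ker P_{<j}$ converges to $X\cap\ker P_{<j}$ for $j\le l$, and $\tilde U_j\supset\gr_jX\supset U_j$ for these $j$. If $l=n'$, then also $P_{\le n}\xi\in U$, whence $P_{n'}\xi\in\gr_{n'}X\subset\tilde U_{n'}$. In view of \eqref{3.nz}, in both cases $U'=P_{\le l}\tilde U$ is admissible of height $l$, and $U'\succ U$.
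\end{proof}

{\it Step 5. Induction.} The space $U=H_{\le n_0}$ is admissible, and $U\times\{0\}$ is attainable at $a^0$ in zero steps. Suppose that $U$ is admissible of height $n<N$ and that $U\times\{0\}$ is attainable at $a^0$. Let $m$ satisfy \eqref{2.shift}. Applying Lemma \ref{Lem.fill} $m$ times with $\lambda=1-n$, we attain $U\times E_m(a^0)$. Then we apply Lemma \ref{Lem.drift}.

In case (a), $U'=U\oplus\R\psi$ is admissible and $U'\succ U$. In case (b), we apply Lemma \ref{Lem.fill} at $a^1$ with $\lambda=\lambda_i(a^1)$ to attain $U\times E_i(a^1)$, and Lemma \ref{Lem.new} then gives an admissible $U'\succ U$. In both cases a drift block brings $U'\times\{0\}$ back to $a^0$.

All the subspaces $U$ obtained in this way lie in $H_{\le\max(n_0,N+2)}$, so only finitely many sequences of dimensions are possible. The indices $m$ and $i$ are also bounded in terms of $N$. Hence we reach an admissible subspace of height $n\ge N$ in a number of steps bounded in terms of $N$ alone. This proves the theorem.
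\end{proof}

\section{The nonlinear case: attractors without finite-dimensional reduction}\label{s4}

We first place infinitely many runs into a single nonlinearity.

\begin{theorem}\label{Th.3d}
Let $d=3$ and $\omega=0$. There is a smooth $f=f(\Psi,\bar\Psi)$, equal to $-\Psi$ for large $|\Psi|$, for which \eqref{1.inf} holds.
\end{theorem}
\begin{proof}
Take disjoint closed intervals $I_1<I_2<\dots$ in $(0,1)$ which accumulate at $1$. Take a smooth locally finite partition of unity $\{\varphi_j\}$ on $[0,1)$ with $\varphi_j=1$ near $I_j$ and $\varphi_1=1$ near $0$.

For each $j$, apply Theorem \ref{Th.key} with $N=M=j$ and $\eb=\eb_j$. It gives a run of length at most $k_j$ at the end of which
\begin{equation}\label{4.end}
\delta r\ne0,\qquad \|\delta r\|_{H^{-1}}+\|r\delta y\|_{L^2}\le2j^{-1/2}\|\delta r\|_{L^2}.
\end{equation}
Put in front of it a drift block \eqref{3.drift}, with $\nu$ replaced by a number $\nu_j$ to be chosen. This block starts from $r=1+e^{-\nu_j}(r_{a^0}-1)$, and for any $\nu_j$ it satisfies (C3) if its duration is large enough.

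System \eqref{2.sys} keeps its form under the change $y\mapsto y_j+\varsigma_jy$, which multiplies $G$ by $\varsigma_j$. With $\varsigma_j=|I_j|/(k_j+3)$ and a suitable $y_j$, the extended run takes place inside $I_j$. Let $(F^j,G^j)$ be the rescaled control. Since $k_j$ does not depend on $\eb_j$, we can choose $\eb_j$ such that
$$
\|\varphi_j(F^j-r+1)\|_{C^j}+\|\varphi_jG^j\|_{C^j}\le2^{-j}.
$$
Then the functions
$$
F=r-1+\sum_j\varphi_j(F^j-r+1),\qquad G=\sum_j\varphi_jG^j
$$
are smooth on $J\times[0,1]$. For $-1\le y\le0$, continue them smoothly as $F=p(y)(r-1)$, $G=g(y)$, where $p=n_0+1$ near $y=-1$, $g(-1)=0$, and $g>0$ on $(-1,0]$. This defines $f$ on a compact part of the half-plane $\Ree\Psi>0$. Extend it to a smooth function equal to $-\Psi$ for large $|\Psi|$.

By (C2), $F=p(y)(r-1)$ and $G=g(y)>0$ in the whole strip $|r-1|\le\rho_0$, $|y|<1$. As long as they stay in this strip, the functions
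$$
y=Y(t),\qquad r=1+\exp\Big(t\Dx+\int_0^tp(Y)\,ds\Big)w,\qquad \dot Y=g(Y),\quad w\in H_{\le n_0},
$$
solve \eqref{2.sys}, and they tend to $(r,y)=(1,-1)$ as $t\to-\infty$. Consider the one which arrives at the initial state of the $j$th extended run. It has $w\in H_1$, so the amplitude of $r-1$ is constant wherever $p=1$. Before the run this amplitude is therefore at most $C_je^{-\nu_j}$, where $C_j$ depends only on the controls with smaller indices. Choosing the $\nu_j$ successively, we keep this solution strictly inside the strip. The same is then true for all nearby $w\in H_{\le n_0}$.

All these solutions are bounded as $t\to-\infty$, so they lie in $\Cal A$. Hence the variation at the end of the $j$th run is the derivative of a curve in $\Cal A$. It equals $\delta\Psi=(1+iy)\delta r+ir\delta y$, where $y$ takes values in $I_j$. By \eqref{4.end},
$$
\|\delta\Psi\|_{H^{-1}}\le C(j^{-1/2}+|I_j|)\|\delta\Psi\|_{L^2}.
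$$
Passing to difference quotients and letting $j\to\infty$, we obtain \eqref{1.inf}.
\end{proof}

In dimension four we allow $f$ to depend on $x$. Every mode can then be controlled directly, and the argument is much shorter.

\begin{theorem}\label{Th.4d}
Let $d=4$ and $\omega\ne0$. There is a smooth $f=f(x,\Psi,\bar\Psi)$, equal to $-\Psi$ for large $|\Psi|$, for which \eqref{1.inf} holds.
\end{theorem}
\begin{proof}
We work with complex functions which are even in each $x_j$, and write $x=(x_1,x')$.

{\it Step 1. The nonlinearity.} Let $\phi(s,x_1)>0$ be smooth and even in $x_1$, equal to $\phi_0=1$ for $s\le0$ and to $\phi_1=e^{4\cos x_1}$ for $s\ge1$. For every $x$, the map
$$
(s,y)\mapsto\Theta(s,y,x)=\int_0^s\phi(s',x_1)\,ds'+iy\phi(s,x_1)
$$
is a diffeomorphism of $\R^2$ onto $\mathbb C$. Define $f$ by
\begin{gather*}
f(x,\Theta,\bar\Theta)=-(1+i\omega)\Dx\Theta+h_1\partial_s\Theta+h_2\partial_y\Theta,\\
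h_1+ih_2=g(y)(S'(y)+i)+(s-S(y))\big(g'(y)+\alpha(y,x)\big)
\end{gather*}
for $y<1$, and put $h_1=h_2=0$ for $y\ge1$. The functions $S$, $g$, $\alpha$ are as follows.

Take disjoint closed intervals $Z_1<Z_2<\dots$ in $(0,1)$, called zones, which accumulate at $1$. Let $S:(-\infty,1)\to[-1,2]$ be smooth, equal to $-1$ for $y\le0$ and on the odd zones, and equal to $2$ on the even zones. Put
$$
g=g_0\Big(1-\sum_j(1-\kappa_j)\varphi_j\Big),\qquad \alpha=\sum_j\alpha_j.
$$
Here $\varphi_j\ge0$ is a fixed bump function with maximum $1$ supported in the second half of $Z_j$, and $0<\kappa_j\le1$. The complex function $\alpha_j$ is even in each space variable, is supported in the first half of $Z_j$, and satisfies $\|\alpha_j\|_{C^j}\le2^{-j}$. Finally, $g_0>0$ on $(-1,1)$ and $g_0=\Lambda(y+1)$ near $y=-1$, where $\Lambda$ is large. We let $g_0$ and its derivatives decay at $1$ so fast that $f$ is smooth for every choice of the $\kappa_j$ and $\alpha_j$. For large $|\Psi|$ we modify $f$ to be $-\Psi$.

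If $\dot Y=g(Y)$ and $|Y|<1$, then $\Psi=\Theta(S(Y),Y,x)$ is a bounded solution. It tends to $-1-i$ as $t\to-\infty$, and $f=\Lambda(\Psi+1+i)$ near that point. So the modes with $|k|^2<\Lambda$ generate a real vector space $\Cal T$ of solutions of the equation of variations, all of which are derivatives of curves in $\Cal A$. By backward uniqueness, $\dim\Cal T(t)$ does not depend on $t$.

In a zone, with $p=0$ for odd and $p=1$ for even zones, the equation of variations is
\begin{equation}\label{4.var}
\Dt v=(1+i\omega)\Cal L_pv+g'(Y)v+\alpha\Ree v,\qquad \Cal L_p=\Dx-\phi_p''/\phi_p.
\end{equation}
The term $g'(Y)v$ only produces a real factor, which we omit. The time $T$ spent in $Z_j$ can be made arbitrarily large by decreasing $\kappa_j$. Between the zones the coefficients depend only on $t$ and $x_1$. So the passage from one zone to the next is a fixed injective real-linear map which preserves each {\it sector} $\{u(x_1)e_{k'}(x')\}$, $k'\in\mathbb N_0^3$.

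Fix an odd zone and all parameters before it. We call a vector attainable at the entrance to or the exit from this or a later zone if it is an $L^2$-limit of values taken there by elements of $\Cal T$, for some choices of the remaining parameters.

{\it Step 2. Crossing one zone.} Let $v^0\ne0$ be attainable at the entrance to a zone, and let its expansion in the eigenfunctions of $\Cal L_p$ contain only eigenvalues $\le\lambda<0$. Let $E$ be the spectral subspace of $\Cal L_p$ for $(\lambda,\infty)$. We claim that every $\xi\in E$ is attainable at the exit.

Let $(0,t_1)$ be the time interval spent in the first half of the zone, and let $\Pi$ be the orthoprojector onto $E$. The map $\alpha_j\mapsto\Pi v(t_1)$ vanishes at $\alpha_j=0$, and its derivative there is onto. Otherwise, there is a nonzero solution $\psi(t)\in E$ of the adjoint equation with $\psi\Ree v=0$ on $(0,t_1)\times\T^4$. As $\psi(t)$ is real analytic in $x$, this gives $\Ree v\equiv0$. Then $\omega\Cal L_p\Imm v=0$ by \eqref{4.var}, which contradicts $\lambda<0$.

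Choose $\gamma>\lambda$ below the spectrum of $\Cal L_p$ on $E$. By the inverse function theorem, as $T\to\infty$ there are $\alpha_j\to0$ in a fixed finite-dimensional space such that
$$
\Pi v(t_1)=e^{\gamma T}e^{-(1+i\omega)(T-t_1)\Cal L_p}\xi,
$$
since the right-hand side tends to zero. Then $e^{-\gamma T}v(T)=\xi+O(e^{(\lambda-\gamma)T})$, which proves the claim.

{\it Step 3. Induction.} The eigenvalues of $\Cal L_1$ are $-\mu_l-|k'|^2$, where $\mu_0=0$ has the eigenfunction $\phi_1$. Since $\<\phi_1''/\phi_1\>=8$, by \eqref{2.as} we can fix $l$ with $\mu_l>l^2+7$. Let $\Cal H_n$ be the complex span of the modes with $|k|^2\le n$. Take $\Lambda>l^2+3$. Then $\Cal T$ contains a solution which is nonzero and orthogonal to $\Cal H_{l^2+2}$ at the entrance to the fixed zone. By Step 2, $\Cal H_{l^2+2}$ is attainable at the exit.

Suppose that $\Cal H_n$, $n\ge l^2+2$, is attainable at the exit from an odd zone. Choose $k'\in\mathbb N_0^3$ with $n-l^2-2\le|k'|^2\le n-l^2$. The intersection of $\Cal H_n$ with this sector has complex dimension at least $l+1$. So its image at the entrance to the next zone contains a nonzero vector orthogonal to the first $l$ eigenfunctions of $\Cal L_1$ in the sector. The eigenvalues present in this vector are at most $-\mu_l-|k'|^2<-n-5$.

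By Step 2, $\phi_1(x_1)e_{k''}(x')$ is attainable at the exit, where $k''$ is chosen with $n+2\le|k''|^2\le n+4$. Its image at the entrance to the following zone is a nonzero vector of the sector $k''$, so it contains only eigenvalues $\le-n-2$ of $\Cal L_0=\Dx$. By Step 2 again, $\Cal H_{n+1}$ is attainable at the exit.

Thus, for any $N$, we can fix the parameters in finitely many zones so that some nonzero $v\in\Cal T$ satisfies $\|v(t)\|_{H^{-1}}\le N^{-1}\|v(t)\|_{L^2}$ at the end of them. Doing this for $N=1,2,\dots$ on consecutive groups of zones gives \eqref{1.inf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.main}]
Assume (ii). The difference $v$ of two trajectories in $\Cal A$ is a bounded solution of
$$
\Dt v-(1+i\omega)\Dx v+a(t,x)v+b(t,x)\bar v=0,\qquad \|a\|_{C^1_b}+\|b\|_{C^1_b}\le K,
$$
where $K$ does not depend on the trajectories. For $d=3$ and $\omega\ne0$, \cite[Corollary 2.8]{K} states that there are a finite-rank Fourier projector $P$ and constants $C,\theta$, depending only on $K$ and $\omega$, such that every such solution satisfies
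$$
\|v(t)\|_{L^2}\le Ce^{-\theta t}\|Pv(0)\|_{L^2},\qquad t\le0.
$$
For $d\le2$ the gaps between the values of $|k|^2$ are unbounded \cite{Ri}, and the same estimate follows from the spectral gap condition, see \cite{Z}. Since $\|v(0)\|_{H^2}\le C\|v(-1)\|_{L^2}$, we obtain (i).

Suppose that (ii) fails. Then either $\omega=0$ and $d\ge3$, or $\omega\ne0$ and $d\ge4$. Solutions on a torus of lower dimension are also solutions on $\T^d$, so Theorem \ref{Th.3d} or Theorem \ref{Th.4d} gives an $f$ with \eqref{1.inf}. Hence there are differences $v_j$ of points of $\Cal A$ such that $v_j/\|v_j\|_\Phi$ tends to zero in $H^{-1}$, and therefore weakly in $\Phi$. It follows that $\|Pv_j\|_\Phi/\|v_j\|_\Phi\to0$ for every bounded finite-rank operator $P$. This excludes Lipschitz Man\'e projectors and Lipschitz graphs. It also excludes finite-dimensional $C^1$-submanifolds, because the normalized differences of points of a compact subset of such a manifold form a precompact set in $\Phi$.
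\end{proof}

\begin{remark}
The proof of Theorem \ref{Th.3d} uses $f$ only on a compact set. The change $\Psi\mapsto\Psi_0+\varsigma\Psi$ moves this set into any given disc. So, for $\omega=0$ and $d\ge3$, the classical nonlinearity $(1+i\beta)\Psi-(1+i\gamma)\Psi|\Psi|^2$ can be changed inside an arbitrarily small disc so that \eqref{1.inf} holds. The modified equation remains dissipative by the maximum principle for $|\Psi|^2$.
\end{remark}

\begin{remark}\label{Rem.open}
For nonlinearities independent of $x$, Theorem \ref{Th.main} settles all cases except $d\ge4$, $\omega\ne0$. We do not know whether the dependence on $x$ can be removed there, since the triangular structure of \eqref{3.I} and \eqref{3.II} is lost when $\omega\ne0$. Moreover, our examples are $C^\infty$ but not analytic. They do not decide whether the unmodified cubic equation has a Lipschitz Man\'e projector when (ii) fails.
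\end{remark}

\end{document}
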